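\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coeff}{coeff}

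\begin{document}

\title[Smoothable simple CY singularities]
{On smoothability of cones over K3 surfaces \\ and of simple Calabi--Yau singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the affine cone over a polarized K3 surface of genus greater than $33$ is never smoothable, as predicted by Coughlan and Sano. In every dimension, we prove that smoothable Gorenstein log canonical singularities with a single lc place, centered at the point, are bounded up to degeneration to a cone.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Pinkham \cite{Pin74} proved that a simple elliptic singularity is smoothable if and only if its degree is at most $9$. He extended the deformations of the affine cone over an elliptic curve to the projective cone, where a smoothing produces a del Pezzo surface.

The first case in dimension $3$ is the affine cone
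\[
C_a(S,L):=\Spec R(S,L), \qquad R(S,L):=\bigoplus_{k\ge 0}H^0(S,kL),
\]
over a polarized K3 surface of genus $g=L^2/2+1$. For a \emph{general} primitively polarized $(S,L)$, Coughlan and Sano \cite{CS18} proved that it is smoothable exactly when $g\le 10$ or $g=12$. They also found smoothable cones of genus up to $33$, and predicted in \cite[Section 4]{CS18} that no cone of larger genus is smoothable. Our first result confirms this.

\begin{thm}\label{thm:K3}
Let $L$ be an ample line bundle on a K3 surface $S$, possibly with Du Val singularities. If $C_a(S,L)$ is smoothable, then $L^2\le 64$, that is, $g\le 33$.
\end{thm}

Equality holds for a smooth quartic with $L=\cO_S(4)$. Pinkham's method requires that $T^1$ of the cone has no part of positive weight. For a smooth K3 surface the weights of $T^1$ are symmetric about $0$, so this fails for every smoothable cone. The difficulty is real, since there are surfaces of general type whose affine cone is smoothable while the projective cone is not \cite[Section 2]{CS18}.

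We do not compactify the smoothing. We find a Fano variety as an exceptional divisor over its total space, and this needs neither a grading nor a restriction on the dimension. A \emph{simple Calabi--Yau (CY) singularity} is a Gorenstein lc singularity $x\in X$ with exactly one lc place, whose center is $x$. The lc place defines a graded ring $\gr\cO_{X,x}$ (Definition \ref{defn:simple}).

\begin{thm}[=Theorem \ref{thm:fano}]\label{thm:introfano}
If a simple CY singularity $x\in X$ is smoothable, then there is a Fano variety $Y$ with canonical singularities and a member $S=(s=0)\in|{-}K_Y|$ such that $(Y,S)$ is plt,
\[
\gr\cO_{X,x}\simeq R(Y,-K_Y)/(s),
\]
and every singularity of $Y\setminus S$ is smoothable.
\end{thm}

In Section \ref{sec:K3} we deduce Theorem \ref{thm:K3} by exhibiting a non-smoothable point on each Gorenstein canonical Fano $3$-fold of degree greater than $64$. In Section \ref{sec:bdd} we obtain a qualitative form of Pinkham's bound in all dimensions.

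\begin{thm}[=Theorem \ref{thm:bdd}]\label{thm:introbdd}
For smoothable simple CY singularities $x\in X$ of fixed dimension, the graded rings $\gr\cO_{X,x}$ form a bounded family. The multiplicity and the embedding dimension of $x\in X$ are bounded as well.
\end{thm}

Finiteness results of this kind were known for special equations. These include the $95$ weights of nondegenerate hypersurface simple K3 singularities \cite{Yon90}, and quasismooth weighted CY hypersurfaces \cite{JK01} and complete intersections \cite{Che15}. See \cite{FL23} for the role of these singularities in the deformation theory of CY varieties. For klt singularities, Han, Liu and Moraga \cite{HLM19} used plt blow-ups and Birkar's theorem \cite{Bir21} to prove boundedness up to degeneration, under lower bounds on log discrepancies. We use the same two tools, applied to the total space of the smoothing.

The ground field is $\bC$.

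\section{A Fano variety attached to a smoothing}\label{sec:fano}

Our terminology for singularities of pairs is that of \cite{KM98}. An \emph{lc place} is a prime divisor over the variety with log discrepancy $0$.

\begin{defn}\label{defn:simple}
A normal Gorenstein singularity $x\in X$ of dimension $n\ge 2$ is a \emph{simple CY singularity} if $X$ is lc, has exactly one lc place $E$, and the center of $E$ is $x$. We put $\fb_k:=\{g\in\cO_{X,x}\mid \ord_E g\ge k\}$ and
\[
\gr\cO_{X,x}:=\bigoplus_{k\ge 0}\fb_k/\fb_{k+1},\qquad
\deg(x\in X):=\lim_{k\to\infty}\frac{\dim\cO_{X,x}/\fb_k}{k^n/n!}.
\]
The singularity is \emph{of Cartier type} if $\gr\cO_{X,x}\simeq R(S,L)$ as graded rings for an ample line bundle $L$ on a projective variety $S$. Its degree is then $L^{n-1}$.
\end{defn}

The singularity need not be isolated. For $n=2$ we get the simple elliptic singularities, and the isolated ones with $n=3$ are the simple K3 singularities of \cite{IW92}.

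\begin{eg}\label{eg:cone}
Let $S$ be a projective variety with canonical singularities such that $K_S\sim 0$ and $H^i(S,\cO_S)=0$ for $0<i<\dim S$. Let $L$ be an ample line bundle. The vertex of $C_a(S,L)$ is a simple CY singularity, whose lc place is the zero section of $L^{-1}$ (cf.\ \cite[Section 3.1]{Kol13}). Its graded ring is $R(S,L)$, so it is of Cartier type.
\end{eg}

A \emph{deformation} of $x\in X$ is a flat morphism $f\colon\cX\to T$ of finite type to a smooth pointed curve $0\in T$ with $f^{-1}(0)=X$. Here $X$ may be replaced by an \'etale neighborhood of $x$. We say that $x\in X$ is \emph{smoothable} (resp.\ \emph{deforms to canonical singularities}) if, for some deformation, all the other fibers are smooth (resp.\ canonical). For isolated singularities, smoothability in this sense agrees with analytic smoothability by \cite{Elk73}. We freely shrink $\cX$ to an affine neighborhood of $x$, and write $t$ for a local parameter of $T$ at $0$.

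The first step is to extract a suitable Koll\'ar component (cf.\ \cite[Lemma 1]{Xu14}).

\begin{prop}\label{prop:extract}
Let $f\colon\cX\to T$ be a deformation of a simple CY singularity $x\in X$ whose other fibers are canonical. After a finite base change of $T$, there is a projective birational morphism $\pi\colon\cY\to\cX$ from a normal variety with the following properties.
\begin{enumerate}
\item[(i)] $\pi$ is an isomorphism over $\cX\setminus\{x\}$, the fiber $Y:=\pi^{-1}(x)_{\rm red}$ is a prime divisor, and $-Y$ is $\bQ$-Cartier and $\pi$-ample.
\item[(ii)] $\pi^*X=\tilde X+Y$, where $\tilde X$ is the strict transform of $X$.
\item[(iii)] $(\cY,Y)$ is plt, $(\cY,\tilde X+Y)$ is lc, and
\[
K_{\cY}+\tilde X+Y=\pi^*(K_{\cX}+X)\sim 0.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\cX$ is normal and Gorenstein with $K_{\cX}\sim 0$. By inversion of adjunction (\cite{Kaw07}, \cite[Theorem 5.50]{KM98}), the pair $(\cX,X)$ is lc, is plt outside $x$, and is not plt at $x$. So its lc centers are $X$ and $x$. In particular $\cX$ is klt.

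Take a log resolution $\mu\colon W\to\cX$ of $(\cX,X)$ and an effective exceptional $\bQ$-divisor $F$ such that $-F$ is $\mu$-ample. Let $F_1,\ldots,F_l$ be the exceptional prime divisors on $W$ which are lc places of $(\cX,X)$. Then $l\ge 1$, and they all lie over $x$. After perturbing $F$, we may assume that
\[
\lambda:=\min_i\frac{\ord_{F_i}t}{\coeff_{F_i}F}
\]
is attained only at $i=1$. Choose a general effective $\bQ$-divisor $G\sim_{\bQ}-F$, so that $\mu^*\mu_*G=G+F$. For a small rational number $\epsilon>0$, put
\[
\Gamma:=(1-\epsilon)X+\epsilon\lambda\,\mu_*G.
\]
The log discrepancy of $F_i$ for $(\cX,\Gamma)$ is $\epsilon(\ord_{F_i}t-\lambda\coeff_{F_i}F)$, and every other divisor on $W$ has positive log discrepancy. Hence $(\cX,\Gamma)$ is lc and $F_1$ is its only lc place.

By \cite{BCHM10}, applied to the klt pair $(\cX,(1-\delta)\Gamma)$ with $0<\delta\ll1$, we can extract $Y:=F_1$ and pass to the ample model of $-Y$ over $\cX$. This gives $\pi\colon\cY\to\cX$ satisfying (i). The pair $(\cY,Y+\pi^{-1}_*\Gamma)$ is plt, hence so is $(\cY,Y)$. As $Y$ is an lc place of $(\cX,X)$, we obtain (iii).

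It remains to achieve (ii). Let $m:=\ord_Yt$ and make the base change $T'\to T$ given by $t=(t')^m$. The variety $\cX':=\cX\times_TT'$ is normal, since the fibers of $f$ are normal. Let $\cY'$ be the normalization of $\cY\times_TT'$. The finite morphism $q\colon\cY'\to\cY$ is totally ramified along $\tilde X$ and is \'etale over all other points of codimension one. So $Y':=q^*Y$ is reduced, $t'$ vanishes to order one along it, and
\[
K_{\cY'}+Y'=q^*\Bigl(K_{\cY}+Y+\bigl(1-\tfrac1m\bigr)\tilde X\Bigr).
\]
The pair on the right is plt, being a convex combination of the two pairs in (iii). Thus $(\cY',Y')$ is plt and $Y'$ is normal \cite[Propositions 5.20 and 5.51]{KM98}. Moreover $Y'$ is connected, because it is the fiber of $\cY'\to\cX'$ over $x$. Hence $Y'$ is irreducible. The remaining assertions of (i) and (iii) are preserved by the base change.
\end{proof}

We now identify $Y$. The description of the graded ring of a Koll\'ar component in Claim \ref{claim:grY} is standard (cf.\ \cite[Section 2.4]{LX20}). We include it because we need to follow it along $\tilde X$.

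\begin{thm}\label{thm:fano}
Let $x\in X$ be an $n$-dimensional simple CY singularity which deforms to canonical singularities. Then there are an $n$-dimensional Fano variety $Y$ with canonical singularities and a prime divisor $S=(s=0)\in|{-}K_Y|$ such that the following hold.
\begin{enumerate}
\item[(i)] $(Y,S)$ is plt, $S$ has canonical singularities, and $K_S\sim 0$.
\item[(ii)] $\gr\cO_{X,x}\simeq R(Y,-K_Y)/(s)$ as graded rings. In particular we have $\deg(x\in X)=(-K_Y)^n$.
\item[(iii)] If $x\in X$ is of Cartier type, then $K_Y$ is Cartier and the polarized variety in Definition \ref{defn:simple} is $(S,-K_Y|_S)$.
\item[(iv)] If $x\in X$ is smoothable, then $Y$ can be chosen so that every singularity of $Y\setminus S$ is smoothable.
\end{enumerate}
\end{thm}

\begin{proof}
Take a deformation whose other fibers are canonical, and choose a smoothing if one exists. Let $\pi\colon\cY\to\cX$ be as in Proposition \ref{prop:extract}. Then $\cY$ is klt and $Y$ is normal and projective. Put $S:=(Y\cap\tilde X)_{\rm red}$. Since $\tilde X$ is $\bQ$-Cartier and meets $Y$, the set $S$ is non-empty of pure dimension $n-1$.

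The flat morphism $\cY\setminus\tilde X\to T$ has $Y\setminus S$ as its scheme-theoretic central fiber, and its other fibers are those of $f$. This proves (iv).

Let $\eta$ be a generic point of $S$. At $\eta$, the pair $(\cY,\tilde X+Y)$ is a two-dimensional lc singularity with two boundary components of coefficient one. By the classification of such pairs (\cite[Theorem 4.15]{KM98}, \cite[Section 3.3]{Kol13}), its completed strict henselization is a cyclic quotient of a smooth surface germ with its two coordinate axes. The function $t$ is invariant and its divisor is $\tilde X+Y$. So we can choose coordinates $a,b$ in which
\begin{equation}\label{eq:local}
\cY=\bA^2_{a,b}\Big/\tfrac1c(1,-1),\qquad Y=(a=0),\qquad \tilde X=(b=0),\qquad t=ab
\end{equation}
for some $c\ge 1$. Both $Y$ and $\tilde X$ are regular at $\eta$, with local parameters $b^c$ and $a^c$ respectively.

\begin{claim}\label{claim:S}
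$\tilde X$ is normal and $S\subset\tilde X$ is the lc place $E$ of $X$. Moreover $Y$ is a Fano variety with canonical singularities, $S\in|{-}K_Y|$, and (i) holds.
\end{claim}

\begin{proof}[Proof of Claim]
The divisor $\tilde X$ is Cohen--Macaulay by \cite[Corollary 5.25]{KM98}. It is regular in codimension one by \eqref{eq:local} and $\tilde X\setminus S\simeq X\setminus\{x\}$. Hence it is normal.

Let $\Omega$ be a generator of $\omega_{\cY}(\tilde X+Y)$. Outside $S$, both $\tilde X$ and $Y$ are Cartier, so the residues of $\Omega$ generate $\omega_{\tilde X}$ and $\omega_Y$ there. In \eqref{eq:local}, $\Omega$ has logarithmic poles along both axes, so both residues have a simple pole along every component of $S$. This gives
\[
K_{\tilde X}+S=(\pi|_{\tilde X})^*K_X,\qquad K_Y+S\sim 0.
\]
Thus every component of $S$ is an lc place of $X$. It follows that $S=E$ is irreducible and that $(\tilde X,S)$ is plt. So $S$ is normal, and it is klt together with the different coming from $\tilde X$. This different is an integral divisor because $K_{\tilde X}+S$ is Cartier, so it vanishes. Therefore $K_S\sim 0$ and $S$ is canonical.

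The different on $S$ coming from $Y$ is effective and numerically trivial, so it vanishes too. By inversion of adjunction \cite[Theorem 4.9]{Kol13}, $(Y,S)$ is plt near $S$. It is klt outside $S$ because $(\cY,Y)$ is plt.

By \eqref{eq:local}, we have $S=c\tilde X|_Y\sim_{\bQ}-cY|_Y$. Hence $-K_Y\sim S$ is $\bQ$-Cartier and ample. Finally, as in \cite[Proposition 2.2]{San21}, the discrepancies of exceptional divisors over $(Y,S)$ are integers greater than $-1$, so $Y$ is canonical.
\end{proof}

Put
\[
\fa_k:=\{g\in\cO_{\cX,x}\mid\ord_Yg\ge k\},\qquad V_j:=H^0(Y,\cO_Y(jS))\subset\bC(Y).
\]
Note that $V_j=0$ for $j<0$ and that $R(Y,-K_Y)/(s)=\bigoplus_{j\ge0}V_j/V_{j-1}$.

\begin{claim}\label{claim:grY}
For $k\ge 0$, the map $g\mapsto(g/t^k)|_Y$ induces an isomorphism $\fa_k/\fa_{k+1}\simeq V_{\lfloor k/c\rfloor}$.
\end{claim}

\begin{proof}[Proof of Claim]
Consider the exact sequence
\[
0\to\cO_{\cY}(-(k+1)Y)\to\cO_{\cY}(-kY)\to\cQ_k\to 0.
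\]
The first two sheaves are Cohen--Macaulay by \cite[Corollary 5.25]{KM98}. So $\cQ_k$ is a Cohen--Macaulay $\cO_Y$-module of rank one, and in particular it is reflexive. Division by $t^k$ embeds it in $\bC(Y)$, with image $\cO_Y$ outside $S$. In \eqref{eq:local}, $\cQ_k$ is generated by $a^kb^{k-c\lfloor k/c\rfloor}$, which is sent to $(b^c)^{-\lfloor k/c\rfloor}$. Hence the image is $\cO_Y(\lfloor k/c\rfloor S)$.

Since $K_{\cY}\sim 0$ and $-Y$ is $\pi$-ample, the Kawamata--Viehweg vanishing theorem gives $R^1\pi_*\cO_{\cY}(-(k+1)Y)=0$. The claim follows by applying $\pi_*$.
\end{proof}

Let $\bar\fa_k$ be the image of $\fa_k$ in $\cO_{X,x}$. Since $\ord_Yt=1$, we have $\fa_k\cap(t)=t\fa_{k-1}$. So Claim \ref{claim:grY} gives isomorphisms
\begin{equation}\label{eq:quot}
\bar\fa_k/\bar\fa_{k+1}\simeq\fa_k/(\fa_{k+1}+t\fa_{k-1})\simeq
\begin{cases}
V_j/V_{j-1}& (k=cj),\\
0& (c\nmid k),
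\end{cases}
\end{equation}
which are compatible with multiplication.

We compare this filtration with $\ord_E$. Let $0\neq\bar g\in\bar\fa_k$, with a lift $g\in\fa_k$. In \eqref{eq:local} we can write $g=a^kg'$ with $g'$ a power series in $a,b$, so $\ord_E\bar g\ge k/c$. We may therefore take $k$ maximal for the given $\bar g$. By \eqref{eq:quot}, we then have $k=cj$, and
\[
(g/t^k)|_Y=g'(0,b)/b^{cj}
\]
has a pole of order exactly $j$ along $S$. Thus $g'$ is a unit and $\ord_E\bar g=j$. This shows that $\bar\fa_k=\fb_{\lceil k/c\rceil}$, and \eqref{eq:quot} becomes the isomorphism in (ii). In particular $\dim\cO_{X,x}/\fb_{j+1}=h^0(Y,-jK_Y)$, which gives the degree.

For (iii), suppose that $R(Y,-K_Y)/(s)\simeq R(S',L)$ for an ample line bundle $L$ on $S'$. Taking $\Proj$ identifies $S'$ with $S\subset Y=\Proj R(Y,-K_Y)$. Let $p\in S$. For $k\gg0$, there are sections of $kL$ and $(k+1)L$ which do not vanish at $p$. Lift them to homogeneous elements $g_k,g_{k+1}\in R(Y,-K_Y)$. On the chart $(g_kg_{k+1}\neq0)$, the quotient $g_{k+1}/g_k$ is a homogeneous unit of degree one, so $S$ is defined there by the single function $sg_k/g_{k+1}$. Hence $S$ is Cartier, and $\cO_Y(S)|_S=\cO_Y(1)|_S\simeq L$.
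\end{proof}

For cones over manifolds, the necessary condition in Theorem \ref{thm:fano} is also sufficient.

\begin{cor}\label{cor:criterion}
Let $(S,L)$ be as in Example \ref{eg:cone} with $S$ smooth. Then $C_a(S,L)$ is smoothable if and only if there is a Gorenstein canonical Fano variety $Y$ such that $S\in|{-}K_Y|$, $L\simeq-K_Y|_S$, and every singularity of $Y$ is smoothable.
\end{cor}

\begin{proof}
A variety is smooth along a smooth Cartier divisor, so the necessity follows from Theorem \ref{thm:fano}.

For the converse we sweep out the cone, following \cite{Pin74}. As $S$ is smooth and ample, $Y$ has finitely many singular points, and none lies on $S$. We have $H^1(Y,kS)=0$ for $k\ge-1$, so $R(Y,-K_Y)/(s)=R(S,L)$. Thus
\[
s\colon\Spec R(Y,-K_Y)\to\bA^1
\]
is a deformation of $C_a(S,L)$ whose other fibers are isomorphic to $Y\setminus S$. So the semiuniversal deformation of the vertex has fibers, arbitrarily close to the central one, with only smoothable singularities. By openness of versality (cf.\ \cite[Section II.1]{GLS07}), it is versal for the finite set of singular points of such a fiber. Hence it has smooth fibers arbitrarily close to the central one.
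\end{proof}

\section{The degree of a smoothable cone over a K3 surface}\label{sec:K3}

By Theorem \ref{thm:fano}, Theorem \ref{thm:K3} comes down to a question on Fano $3$-folds.

\begin{prob}\label{prob:fano}
Can a Gorenstein canonical Fano $3$-fold $Y$ with $(-K_Y)^3>64$ have only smoothable singularities?
\end{prob}

Prokhorov and Karzhemanov determined all the candidates.

\begin{thm}[{\cite[Theorem 1.5]{Pro05}, \cite{Kar09}; see also \cite[Section 1]{Kar15}}]\label{thm:PK}
A Gorenstein canonical Fano $3$-fold of degree greater than $64$ is one of the following.
\begin{enumerate}
\item[(a)] $\bP(1,1,1,3)$, of degree $72$.
\item[(b)] $\bP(1,1,4,6)$, of degree $72$.
\item[(c)] The image $Y_{70}$ of the anticanonically embedded $\bP(1,1,4,6)\subset\bP^{38}$ under the projection from a singular cDV point. It has degree $70$.
\item[(d)] The anticanonical image $Y_{66}$ of $\bP_{\bP^1}(\cO(5)\oplus\cO(2)\oplus\cO)$. It has degree $66$.
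\end{enumerate}
\end{thm}

We also use a theorem of Altmann \cite{Alt97}. A lattice polygon $P$ with primitive edge vectors, placed at height one in $\bZ^3$, spans a cone which defines an isolated Gorenstein toric singularity $X_P$. The components of the reduced versal base of $X_P$ correspond to the maximal Minkowski decompositions $P=P_0+\cdots+P_k$ into lattice polytopes, and such a component has dimension $k$. A non-trivial summand of $P$ corresponds to a non-empty proper subset of the edge vectors with sum zero. We therefore have:
\begin{enumerate}
\item[$(*)$] \emph{If $X_P$ is singular, and $P$ is a triangle or a quadrilateral other than a parallelogram, then the reduced versal base of $X_P$ is a point. In particular $X_P$ is not smoothable.}
\end{enumerate}

The answer to Problem \ref{prob:fano} is negative.

\begin{prop}\label{prop:four}
Each of the four $3$-folds in Theorem \ref{thm:PK} has a non-smoothable singular point.
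\end{prop}

\begin{proof}
(a) The singular point $\frac13(1,1,1)$ is $X_P$ for the triangle with vertices $(1,0),(0,1),(-1,-1)$. So $(*)$ applies.

\vspace{2mm}

\noindent(b) Let $x_0,x_1,y,z$ be the coordinates of weights $1,1,4,6$. The point $p=(0:0:0:1)$ is the non-isolated singularity $\frac16(1,1,4)$. Dividing first by $\mu_2$, we write it as $Z/\mu_3$, where
\[
Z=(u_0u_2-u_1^2=0)\subset\bA^4_{u_0,u_1,u_2,y}
\]
and $\mu_3$ acts with weights $(1,1,1,2)$. The action is free outside the origin, and the equation has weight $2$.

Suppose that $\cU\to T$ is a smoothing of this singularity. We follow Schlessinger's argument \cite{Sch71}, working with complete local rings. The \'etale $\mu_3$-cover of the punctured spectrum of $Z/\mu_3$ lifts uniquely to the punctured spectrum of $\cU$ modulo $t^k$ for every $k$. Since $Z$ has depth $3$, we have $H^1(Z\setminus\{0\},\cO)=0$. So the functions on these covers form a compatible system of flat equivariant deformations of $Z$, whose invariant rings are $\hat\cO_{\cU,p}/(t^k)$. In the limit we obtain
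\[
\hat\cO_{\cU,p}=B^{\mu_3},\qquad B=\bC[[u_0,u_1,u_2,y,t]]/(\Phi),
\]
where $\Phi$ is a lift of $u_0u_2-u_1^2$ of weight $2$ and $t$ has weight $0$.

No power of $t$ occurs in $\Phi$, so $\Spec B$ contains the $t$-axis. The ring $B$ is normal because $B/(t)$ is. The morphism $\Spec B\to\Spec\hat\cO_{\cU,p}$ is ramified exactly along this axis, which has codimension $3$. By purity of the branch locus, the target is not regular at the generic point of the image of the axis. This is a contradiction, since $\Spec\hat\cO_{\cU,p}$ is regular where $t\neq0$.

\vspace{2mm}

\noindent(c) The singular locus of $\bP(1,1,4,6)$ is the curve $(x_0=x_1=0)$. Its two points with $yz=0$ are of type $\frac14(1,1,2)$ and $\frac16(1,1,4)$, and these are not cDV. After rescaling $z$, we may thus assume that the center of the projection is $(0:0:1:1)$. The forms of degree $12$ which vanish at this point are spanned by $h:=z^2-y^3$ and the forms
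\[
\phi(x_0,x_1)\,y^jz^k\qquad\text{with}\quad\deg\phi=12-4j-6k>0.
\]
So the affine chart $(h\neq0)$ of $Y_{70}$ has coordinate ring
\[
\bigoplus_{l\ge0}\bC[x_0,x_1]_{2l}\cdot A_l,
\]
where $A=\bigoplus A_l\subset\bC(y,z)$ is the graded ring generated by the five elements $y^jz^k/h$, placed in degree $6-2j-3k>0$. With $\xi:=yz/h$ and $\tau:=y^3/z^2$, these elements are $\xi$ and
\[
\frac{y^2}{h}=\xi^2(1-\tau),\quad
\frac{z}{h}=\frac{\xi^3(1-\tau)^2}{\tau},\quad
\frac{y}{h}=\frac{\xi^4(1-\tau)^3}{\tau},\quad
\frac{1}{h}=\frac{\xi^6(1-\tau)^5}{\tau^2}.
\]
The first two formulas show that $\xi^2\tau$ and $\xi^3\tau^{-1}$ lie in $A$. The ring $\bC[\xi,\xi^2\tau,\xi^3\tau^{-1}]$ is spanned by the monomials $\xi^l\tau^\beta$ with $-l/3\le\beta\le l/2$, so it contains all five generators. Hence it equals $A$.

The coordinate ring of the chart therefore has the basis
\[
x_0^{l+\alpha}x_1^{l-\alpha}\xi^l\tau^\beta,\qquad l\pm\alpha\ge0,\quad l+3\beta\ge0,\quad l-2\beta\ge0,
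\]
with $(l,\alpha,\beta)\in\bZ^3$. This means that the chart is $X_P$ for the quadrilateral with vertices $(1,0),(0,3),(-1,0),(0,-2)$. Its edge vectors
\[
(-1,3),\quad(-1,-3),\quad(1,-2),\quad(1,2)
\]
are primitive, and no two are opposite. So $(*)$ applies.

\vspace{2mm}

\noindent(d) The anticanonical class of the $\bP^2$-bundle is $3M-5F$, where $M$ is the tautological class and $F$ is a fiber. Its space of sections is
\[
\bigoplus_{i+j+k=3}H^0(\bP^1,\cO(5i+2j-5)).
\]
A monomial basis is indexed by the $36$ points $(j,k,u)\in\bZ_{\ge0}^3$ with $3j+5k+u\le10$. Their convex hull $Q$ is the pyramid with apex $v=(0,2,0)$ over the quadrilateral with vertices $(0,0,0),(3,0,0),(3,0,1),(0,0,10)$. Since $Y_{66}$ is normal, it is the toric variety of $Q$.

In cyclic order, the facets through $v$ are given by
\[
j\ge0,\qquad u\ge0,\qquad 2j+3k\le6,\qquad 3j+5k+u\le10.
\]
Their primitive inner normals are $(1,0,0)$, $(0,0,1)$, $(-2,-3,0)$ and $(-3,-5,-1)$. Each takes the value $1$ on $(1,-1,1)$, so they are the vertices of a lattice quadrilateral $P$ at height one, and the chart of $Y_{66}$ at $v$ is $X_P$. The edge vectors of $P$ are
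\[
(-1,0,1),\quad(-2,-3,-1),\quad(-1,-2,-1),\quad(4,5,1).
\]
They are primitive, and no two are opposite. So $(*)$ applies again.
\end{proof}

Theorem \ref{thm:K3} is the special case of part (i) below given by Example \ref{eg:cone}.

\begin{thm}\label{thm:dim3}
Let $x\in X$ be a $3$-dimensional simple CY singularity.
\begin{enumerate}
\item[(i)] If it is smoothable and of Cartier type, then $\deg(x\in X)\le64$.
\item[(ii)] If it deforms to canonical singularities, then $\deg(x\in X)\le72$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $(Y,S)$ be as in Theorem \ref{thm:fano}, so that $\deg(x\in X)=(-K_Y)^3$.

(i) Here $Y$ is Gorenstein and $S$ is a Cartier divisor with Du Val singularities. So the singularities of $Y$ along $S$ are hypersurface singularities, which are smoothable. Those outside $S$ are smoothable by Theorem \ref{thm:fano}(iv). By Theorem \ref{thm:PK} and Proposition \ref{prop:four}, we obtain $(-K_Y)^3\le64$.

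(ii) Jiang, Zhang and Zou \cite[Theorem 1.1]{JZZ25} proved that every canonical weak Fano $3$-fold, Gorenstein or not, satisfies $(-K_Y)^3\le72$.
\end{proof}

\begin{eg}
Both bounds are attained. For a smooth quartic $S\subset\bP^3$, the cone $C_a(S,\cO_S(4))$ has degree $64$ and is smoothable by Corollary \ref{cor:criterion}. For a general sextic $S\subset\bP(1,1,1,3)$, the cone $C_a(S,\cO_S(3))$ has degree $72$ and deforms to $\bP(1,1,1,3)\setminus S$, whose only singular point is $\frac13(1,1,1)$. In particular, a cone of genus greater than $33$ can have non-conical deformations, so Theorem \ref{thm:K3} is not explained by a vanishing of $T^1$ in non-zero weights.
\end{eg}

\begin{rem}
For smoothable singularities which are not of Cartier type, we obtain only the bound $72$. We also do not decide the other question of \cite{CS18}, whether the smoothability of $C_a(S,L)$ implies that of the projective cone.
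\end{rem}

\section{Boundedness in arbitrary dimension}\label{sec:bdd}

In dimension at least $4$ there is no classification comparable to Theorem \ref{thm:PK}, and it is not known whether the CY varieties that can occur as the lc place are bounded. Pinkham's bound still has a natural counterpart.

\begin{prob}
Are the smoothable simple CY singularities of a fixed dimension bounded?
\end{prob}

The answer is affirmative once the singularity is replaced by the cone $\Spec\gr\cO_{X,x}$.

\begin{thm}\label{thm:bdd}
For every $n\ge2$, there are an integer $N$ and a flat family of finitely generated graded algebras over a scheme of finite type with the following property. If an $n$-dimensional simple CY singularity $x\in X$ deforms to canonical singularities, then $\gr\cO_{X,x}$ is a member of this family, and the multiplicity and the embedding dimension of $x\in X$ are at most $N$.
\end{thm}

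\begin{proof}
Let $(Y,S)$ be as in Theorem \ref{thm:fano}, and put $\tilde R:=R(Y,-K_Y)$ and $R:=\tilde R/(s)\simeq\gr\cO_{X,x}$. Canonical Fano $n$-folds form a bounded family by \cite[Theorem 1.1]{Bir21}. So there are integers $r$ and $v$, depending only on $n$, such that $-rK_Y$ is Cartier and base point free and $(-K_Y)^n\le v$ (cf.\ \cite[Lemma 2.24]{Bir19}, \cite{Kol93}).

By the Kawamata--Viehweg vanishing theorem, $H^i(Y,kS)=0$ for $i>0$ and $k\ge0$. The sheaves $\cO_Y(kS)$ are Cohen--Macaulay, so Serre duality gives $H^i(Y,kS)=0$ for $i<n$ and $k<0$. For $i\ge1$, these groups are the graded pieces of the $(i+1)$-st local cohomology of the normal ring $\tilde R$ at its vertex (cf.\ \cite{Wat81}). Hence $\tilde R$ is Cohen--Macaulay, and its top local cohomology lies in negative degrees.

Choose $\theta_1,\ldots,\theta_n\in\tilde R_r$ without a common zero on $S$. Then $s,\theta_1,\ldots,\theta_n$ is a homogeneous system of parameters of $\tilde R$, and so it is a regular sequence. The Artinian ring $R/(\theta_1,\ldots,\theta_n)$ vanishes in degrees greater than $-1+1+nr=nr$. Comparing Hilbert series, we see that its length is
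\[
\ell=r^n(-K_Y)^n\le r^nv.
\]
Therefore $R$ is a free module over $\bC[\theta_1,\ldots,\theta_n]$ with at most $r^nv$ homogeneous generators, all of degree at most $nr$. There are finitely many choices for the list of these degrees. For each list, the graded commutative algebra structures on the free module are parametrized by a scheme of finite type, whose coordinates are the coefficients in the multiplication table. The union of these schemes carries the required family.

Finally, lift each $\theta_i$ to an element of $\fb_r\subset\cO_{X,x}$, and let $I$ be the ideal generated by the $n$ lifts. The graded ring of $\cO_{X,x}/I$ is a quotient of $R/(\theta_1,\ldots,\theta_n)$, and the filtration $(\fb_k)$ defines the maximal-adic topology. So $I$ is a parameter ideal of colength at most $\ell$. Hence the multiplicity of $x\in X$ is at most $\ell$, and its embedding dimension is at most $n+\ell-1$.
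\end{proof}

\begin{cor}
In each dimension, the polarized varieties $(S,L)$ as in Example \ref{eg:cone} whose affine cone is smoothable form a bounded family.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:bdd} to the vertex, and recover $(S,L)$ from $R(S,L)$ by taking $\Proj$ with its sheaf $\cO(1)$.
\end{proof}

The last two examples show that neither the passage to the graded ring nor the uniqueness of the lc place can be dropped.

\begin{eg}
Let $f_4(x_0,\ldots,x_3)$ define a quartic surface whose only singularity is a node outside $(x_0=0)$. For $m\ge5$, the hypersurface $(f_4+x_0^m=0)\subset\bA^4$ has an isolated singularity at the origin. The exceptional divisor of its blow-up is the nodal quartic and is Cartier, so this is a simple K3 singularity by inversion of adjunction. It is smoothable and its graded ring is independent of $m$. Its Milnor number is $3^4+(m-4)$ by the L\^e--Yomdin formula, so these singularities do not themselves form a bounded family.
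\end{eg}

\begin{eg}
For every $k\ge3$, there is a rational surface with a negative definite anticanonical cycle of length $k$ whose components have self-intersection at most $-3$. One is obtained by blowing up enough smooth boundary points of a toric surface. The cusp singularity dual to this cycle has multiplicity $k$, and it is smoothable by Looijenga's conjecture, proved in \cite{GHK15}. So smoothable Gorenstein lc singularities with more than one lc place have unbounded multiplicity, already in dimension $2$.
\end{eg}

\end{document}
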